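\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{ass}{Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Rough damping on compact surfaces]
{Uniform stabilization of the wave equation on compact surfaces with
rough locally distributed damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the wave equation
\[
u_{tt}-\Delta_{\M}u+a(x)\,g(u_t)=0\quad\text{on }\M\times\,]0,\infty[,
\]
where $\M$ is a compact surface without boundary, $g$ is a monotone
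feedback and $0\le a\in L^\infty(\M)$. Burq and G\'erard conjectured,
for linear $g$, that the energy decays uniformly exactly when the
averages of $a$ over thin geodesic tubes are bounded below. We prove
this equivalence on every smooth surface, for linear and nonlinear
feedbacks, under a very weak bound on the mean oscillation of $a$. The
bound holds for all sets of finite perimeter and all sets with porous,
possibly fractal, boundary.

We also show that the equivalence fails, within the same class of
dampings, for metrics on the torus whose regularity is arbitrarily
close to $C^{1,1}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\M,\mathbf g)$ be a compact connected Riemannian surface without
boundary and let $\Delta_{\M}$ be its Laplace--Beltrami operator. We
study the problem
\begin{equation}\label{P}
\left\{
\begin{array}{ll}
u_{tt}-\Delta_{\M}u+a(x)\,g(u_t)=0&\text{on }\M\times\,]0,\infty[,\smallskip\\
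u(0)=u^0,\quad u_t(0)=u^1,&
\end{array}\right.
\end{equation}
where $a$ is nonnegative, bounded and measurable, and $g$ is monotone
with linear growth at infinity.

Cavalcanti, Domingos Cavalcanti, Fukuoka and Soriano \cite{CDFS}
constructed open sets of arbitrarily small area on which it suffices
to damp in order to stabilize \eqref{P} uniformly. Their theorem
raises two questions. {\em Which coefficients $a$ stabilize the
system? Can the answer be read off from the geodesics alone?} For
continuous $a$ the answer is the geometric control condition of Rauch
and Taylor \cite{RT} and Bardos, Lebeau and Rauch \cite{BLR}; see
\cite{BG97} for its necessity. By Burq, Dehman and Le Rousseau
\cite{BDL}, this condition remains sufficient for $C^1$ metrics.

For discontinuous $a$, even for the characteristic function of a
region, semiclassical measures no longer determine the dissipation.
Burq and G\'erard \cite{BG} introduced a {\em generalized geometric
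control condition} (Assumption \ref{GGCC} below), proved that it is
always necessary, and conjectured that it is always sufficient. They
proved sufficiency for polygons on flat two-dimensional tori. The
hemisphere had been treated by Lebeau \cite{Le}, and Zoll surfaces of
revolution by Zhu \cite{Zhu}. Rouveyrol \cite{Ro} studied tori of
higher dimension. Recently Jaye and Sethi \cite{JS} proved sufficiency
on the flat torus $\T^2$ under a Sobolev regularity hypothesis on $a$.
Each of these works concerns a special geometry.

Our main goal is to prove the conjecture {\em on every smooth compact
surface} for a large class of dampings. The class contains all bounded
functions of bounded variation, all bounded functions in $H^{1/2}$,
and the characteristic functions of all sets with porous boundary. The
damping region may have empty interior, and no assumption is made on
the geodesic flow. Our second result is that the conjecture is {\em
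false}, for dampings in this class, once the curvature is allowed to
be unbounded, however mildly. We do not settle the case of an
arbitrary measurable $a$ on a smooth surface, and we do not treat
higher dimensions.

The starting point is that a wave of frequency $\lambda$, restricted
to a geodesic, oscillates no faster than $e^{i\lambda t}$. In the
limit it therefore belongs to a Hardy space, and the two-constants
theorem, a classical tool for uncertainty principles \cite{HJ}, shows
that if a wave is not damped then neither are its angular components.
We then select many components whose interference cancels on average.
This step uses $L^2$ arguments in the tradition of H\"ormander
\cite{Ho} and C\'ordoba \cite{Co}. The counterexample uses the grid
states of Gottesman, Kitaev and Preskill \cite{GKP}, and a parity
paradox of a kind known in quantum mechanics \cite{MP}.

Section 2 contains the assumptions and the notation. The results are
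stated in Section 3 and proved in Section 4.

\section{Statement of the Problem}

The metric is smooth, except in Theorem \ref{T2} and its proof. We
write $dx$ for the area element, $B(x,\rho)$ for balls, and
$\Gamma_r(\gamma)$ for the $r$-neighborhood of a geodesic segment
$\gamma$.

\begin{ass}\label{Ag}
The function $g$ is continuous and nondecreasing, $sg(s)>0$ for
$s\neq0$, and $k_1|s|\le|g(s)|\le k_2|s|$ for $|s|\ge1$, where
$k_1,k_2>0$.
\end{ass}

The geometric condition of \cite{BG} is the following.

\begin{ass}\label{GGCC}
There are $T_0,c_0,r_0>0$ such that, for every geodesic segment
$\gamma$ of length $T_0$,
\[
\int_{\Gamma_r(\gamma)}a\,dx\ge c_0\,r,\qquad 0<r\le r_0 .
\]
\end{ass}

\begin{ass}\label{Osc}
The function $a\ge0$ is a uniform limit of bounded measurable
functions $a'$, each of which satisfies, for some $C$ and some
$\kappa\in\,]\frac12,1[$,
\begin{equation}\label{osc}
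\int_{\Gamma_r(\gamma)}\frac1{\rho^2}\int_{B(x,\rho)}
|a'(x)-a'(x')|^2\,dx'\,dx\le C\,r\,
\exp\Big(-\Big(\log\frac r\rho\Big)^{\kappa}\Big)
\end{equation}
for all $0<\rho\le r\le1$ and all geodesic segments $\gamma$ of length
one.
\end{ass}

\begin{remark}\label{ex}
Any bound $Cr(\rho/r)^\sigma$ with $\sigma>0$ is stronger than
\eqref{osc}. Hence Assumption \ref{Osc} holds in the following cases.

(i) $a$ is bounded and belongs to $BV(\M)$ or to $H^{1/2}(\M)$. Here
the integral over all of $\M$ is $O(\rho)$. This includes the
characteristic function of any set of finite perimeter and, by uniform
approximation, any continuous function.

(ii) $a=1_\omega$ and $\partial\omega$ is porous, that is, every small
ball contains a ball of comparable radius which misses
$\partial\omega$. The $\rho$-neighborhood of a porous set occupies a
fraction $O((\rho/r)^\sigma)$ of any ball of radius $r$, and
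$\Gamma_r(\gamma)$ is covered by $O(1/r)$ such balls. Examples are
Lipschitz domains and quasidiscs, such as the von Koch snowflake.
\end{remark}

By the theory of monotone operators, for $(u^0,u^1)\in H^1(\M)\times
L^2(\M)$ problem \eqref{P} has a unique solution in
$C(\R_+;H^1(\M))\cap C^1(\R_+;L^2(\M))$. Its energy
\[
E(t)=\frac12\int_{\M}\big(|u_t|^2+|\nabla u|^2\big)\,dx
\]
satisfies
\begin{equation}\label{diss}
E(0)-E(T)=\int_0^T\!\!\int_{\M}a\,g(u_t)u_t\,dx\,dt .
\end{equation}
We call \eqref{P} {\em uniformly stable} if $E(t)\to0$ as
$t\to\infty$, uniformly for $E(0)$ in bounded sets.

\section{Main Results}

The decay rates are expressed as in Lasiecka and Tataru \cite{LT}. Fix
a continuous, concave, strictly increasing function $\Theta$ with
$\Theta(0)=0$ and
\[
\Theta(sg(s))\ge s^2+g(s)^2\qquad\text{for }|s|\le1 .
\]
Given a constant $C_*>0$, put
\begin{equation}\label{pq}
\mathsf p(s)=(I+\Theta)^{-1}(s/C_*),\qquad
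\mathsf q(s)=s-(I+\mathsf p)^{-1}(s).
\end{equation}

\begin{theorem}\label{T1}
Let $\M$ be a smooth compact connected surface without boundary, and
let Assumptions \ref{Ag} and \ref{Osc} hold. Then problem \eqref{P} is
uniformly stable if and only if Assumption \ref{GGCC} holds. In that
case there are $T,C_*>0$ such that every solution satisfies
\begin{equation}\label{rate}
E(t)\le S\Big(\frac tT-1\Big)\qquad\text{for }t>T,
\end{equation}
where $S'+\mathsf q(S)=0$ and $S(0)=E(0)$.
\end{theorem}

\begin{theorem}\label{T2}
Let $\varpi$ be a concave modulus of continuity with
$\varpi(s)/s\to\infty$ as $s\to0$. There are a metric on $\T^2$ and an
open set $\omega\subset\T^2$ with the following properties.
\begin{enumerate}
\item The metric is smooth off one closed geodesic, and its first
derivatives have modulus of continuity $\varpi$.
\item The function $a=1_\omega$ satisfies Assumptions \ref{GGCC} and
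\ref{Osc}.
\item Problem \eqref{P} is not uniformly stable for any $g$ satisfying
Assumption \ref{Ag}.
\end{enumerate}
\end{theorem}

\begin{remark}
For $g(s)=s$, estimate \eqref{rate} gives $E(t)\le Ce^{-ct}E(0)$. If
$g(s)=|s|^{m-1}s$ near the origin, with $m>1$, it gives
$E(t)=O(t^{-2/(m-1)})$. The proof goes through the observability
inequality \eqref{obs}, which is monotone in $a$. So \eqref{rate} also
holds for every bounded measurable damping that dominates one
satisfying Assumptions \ref{GGCC} and \ref{Osc}.
\end{remark}

\begin{remark}
The damping region can be made nowhere dense as well as small. Start
from a thin closed neighborhood of the edges of a fine triangulation,
which satisfies Assumption \ref{GGCC}. Remove open discs with dense
centers and radii $\rho_i$. The perimeter stays finite, and each tube
$\Gamma_r(\gamma)$ loses area $O(r\sum\rho_i)$. Thus Theorem \ref{T1}
applies when $\sum\rho_i$ is small.
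\end{remark}

\section{Proof of the Main Results}

\subsection{Preliminaries}

We write $\la z\ra=(1+|z|^2)^{1/2}$ and $D=-i\partial$, and $\|\cdot\|$
is the $L^2$ norm.

Let $\omega$ be a probability measure, $0\le\alpha\le1$, $\Phi\ge0$
and $0<\theta<1$. Then
\begin{equation}\label{jen}
\int\alpha\,d\omega\ge\theta\quad\Longrightarrow\quad
\exp\int\log\Phi\,d\omega\le
2\Big(\int\alpha\Phi\,d\omega\Big)^{\theta}
\Big(\int\Phi\,d\omega\Big)^{1-\theta}.
\end{equation}
To see this, decrease $\alpha$ so that its integral equals $\theta$,
and apply Jensen's inequality to $\alpha\omega/\theta$ and to
$(1-\alpha)\omega/(1-\theta)$.

Let $P_s$ denote convolution with the Poisson kernel
$s/(\pi(s^2+t^2))$. If $F$ belongs to the Hardy space $H^2$ or
$H^\infty$ of the lower half-plane, then $P_sF(t)=F(t-is)$ and
\begin{equation}\label{sub}
\log|P_sF|\le P_s\log|F| .
\end{equation}

\begin{lemma}\label{Lh}
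Let $\alpha:\R\to[0,1]$ be measurable, $0<\theta<1$, and
$Z=\{P_s\alpha<\theta\}$.

{\rm(i)} For $F$ as above, outside $Z$ we have
\[
|P_sF|^2\le2\big(P_s(\alpha|F|^2)\big)^\theta\big(P_s|F|^2\big)^{1-\theta}.
\]

{\rm(ii)} For $G\in L^2+L^\infty$ we have
$\int_Z\alpha|P_{s/2}G|^2dt\le C\theta\int|G|^2dt$. If $s\le1$ and
$\alpha$ is supported in $[-1,1]$, the last $dt$ may be replaced by
$dt/(1+t^2)$.
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{jen} and \eqref{sub}. If an interval of
length $s$ meets $Z$, the integral of $\alpha$ over it is at most
$2\pi\theta s$. Hence $P_{s/2}(\alpha1_Z)\le C\theta$, and under the
additional hypotheses $P_{s/2}(\alpha1_Z)\le C\theta/(1+t^2)$. Since
$|P_{s/2}G|^2\le P_{s/2}|G|^2$, part (ii) follows.
\end{proof}

Next we recall some facts on coherent states; see \cite{Fo}. Let
$U(t)=e^{-itD^2/2}$ act on $L^2(\R_y)$. For $z=(q,p)\in\R^2$ put
\[
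\phi_z(y)=\pi^{-1/4}e^{ip(y-q)-(y-q)^2/2},\quad \ell_tz=q+tp,\quad
G_t(y)=\frac{e^{-y^2/(1+t^2)}}{\sqrt{\pi(1+t^2)}} .
\]
Then $|U(t)\phi_z|^2=G_t(\cdot-\ell_tz)$. For $f\in\mathcal S(\R)$ set
\[
v(t)=U(t)f,\qquad H(z)=\frac1{2\pi}|\la f,\phi_z\ra|^2,\qquad
d\mu=H\,dz .
\]
We have $f=\frac1{2\pi}\int\la f,\phi_z\ra\phi_z\,dz$ and
$\mu(\R^2)=\|f\|^2$, and $\log H+|z|^2/2$ is subharmonic. Moreover,
\begin{equation}\label{push}
\text{the image of $\mu$ under $\ell_t$ has density }G_t*|v(t)|^2 .
\end{equation}
For $W\ge1$, \eqref{push} bounds the mass of $v(t)$ in
$\{|y-\ell_tz|\le W\}$ by $C\mu\{z':|\ell_t(z'-z)|\le2W\la t\ra\}$.
Substituting $t=\tan\vartheta$, we obtain
\begin{equation}\label{tube}
\int_\R\int_{|y-\ell_tz|\le W}|v|^2\,dy\,\frac{dt}{1+t^2}
\le C\int\frac{W}{W+|z-z'|}\,d\mu(z').
\end{equation}

The link with Hardy spaces is the formula
\begin{equation}\label{line}
F(t):=e^{-itp^2/2}v(t,q+tp)=\frac1{\sqrt{2\pi}}\int
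e^{iq\xi-it(\xi-p)^2/2}\hat f(\xi)\,d\xi .
\end{equation}
It shows that $F\in H^\infty$, and that applying $P_s$ to $F$ amounts
to replacing $f$ by $e^{-s(D-p)^2/2}f$. In particular
$|P_1F(0)|^2=\sqrt\pi\,H(z)$.

Finally, let $\alpha(t,y)$ be real, bounded and compactly supported in
$\{|t|\le1\}$. Define
\begin{gather*}
A=\int U(-t)\alpha(t,\cdot)U(t)\,dt,\qquad
\bar\alpha(z)=\la A\phi_z,\phi_z\ra,\\
B(z,z')=\la A\phi_z-\bar\alpha(z)\phi_z,\phi_{z'}\ra .
\end{gather*}

\begin{lemma}\label{Lb}
We have
$\iint\la z-z'\ra|B(z,z')|^2dz\,dz'\le C\|\alpha\|^2_{L^2(\R^2)}$.
\end{lemma}

\begin{proof}
By approximation we may take $\alpha$ smooth. Write
$\alpha(t,y)=\int\hat\alpha(t,\xi)e^{iy\xi}d\xi$ and
$E_\zeta=e^{i(\zeta_1y+\zeta_2D)}$. Since
$U(-t)e^{iy\xi}U(t)=E_{(\xi,t\xi)}$, we have
$A=\int\hat A(\zeta)E_\zeta\,d\zeta$ with
$\hat A(\xi,t\xi)=\hat\alpha(t,\xi)/|\xi|$. Thus
$\int|\zeta||\hat A|^2d\zeta\le C\|\alpha\|^2$. Put
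$\chi_\zeta=E_\zeta\phi_0-\la E_\zeta\phi_0,\phi_0\ra\phi_0$. A
translation in phase space gives
\[
|B(z,z+w)|=\Big|\int e^{iz\cdot\zeta}\hat A(\zeta)
\la\chi_\zeta,\phi_w\ra\,d\zeta\Big| .
\]
The integral $\int\la w\ra|\la\chi_\zeta,\phi_w\ra|^2dw$ is
$O(|\zeta|^2)$ for $|\zeta|\le1$, because $\chi_0=0$. It is
$O(|\zeta|)$ for $|\zeta|\ge1$, because $E_\zeta\phi_0$ is a coherent
state centered at distance $|\zeta|$ from the origin. Plancherel's
theorem in $z$ concludes the proof.
\end{proof}

\subsection{An inequality for the Schr\"odinger equation}

The following estimate is the core of the argument. It requires no
regularity of $\alpha$.

\begin{proposition}\label{Model}
Given $c_1,R_1>0$, there are $C,N_0$ with the following property. Let
$N\ge N_0$ and $k=\log N$. Let $\alpha:\R^2\to[0,1]$ be measurable and
compactly supported in $\{|t|\le1\}$. Let $f\in\mathcal S(\R)$ satisfy
$\|f\|\le1$ and $\|yf\|+\|Df\|\le N$, and suppose that $v(t)=U(t)f$
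satisfies
\begin{equation}\label{hyp}
\iint\alpha(t,y)\int_{|y'-y|\le R_1}|v(t,y')|^2\,dy'\,dy\,dt\ge c_1 .
\end{equation}
Then
\[
\delta:=\iint\alpha|v|^2\,dy\,dt\ge\exp\big(-C\sqrt k\,\log k\big).
\]
\end{proposition}

\begin{proof}
Constants depend only on $c_1$ and $R_1$, and $N$ is large. By
\eqref{push} and \eqref{hyp},
\[
\int\bar\alpha\,d\mu=\iint\alpha\,(G_t*G_t*|v(t)|^2)\,dy\,dt\ge c .
\]
Also $\bar\alpha\le2$ and $\int|z|^2d\mu\le CN^2$. So there is $c_2>0$
such that
\[
\mathcal D=\{z:|z|\le N^2,\ \bar\alpha(z)\ge c_2\}
\quad\text{satisfies}\quad\mu(\mathcal D)\ge c_2 .
\]
For $z\in\mathcal D$ and integers $j\ge0$ define
\[
\rho_j(z)=2^{-j}\mu\{z':|z'-z|\le2^j\},\qquad
\Lambda(z)=\max_j\rho_j(z).
\]
Then $cN^{-2}\le\Lambda\le1$. Since $\rho_j\le2^{-j}$, it follows that
\begin{equation}\label{cord}
\int\la z-z'\ra^{-1}d\mu(z')\le C\sum_j\rho_j(z)\le Ck\Lambda(z).
\end{equation}
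Let $j(z)$ be the least $j$ with $\rho_j(z)\ge k^{-4}\Lambda(z)$. It
takes at most $Ck$ values. We distinguish two cases.

\medskip
\noindent{\em Case (I): the set $\{z\in\mathcal D:2^{j(z)}\le k^2\}$
has $\mu$-measure at least $c_2/2$.}

Remove from this set the points where
$H(z)<k^{-5}\mu\{|z'-z|\le k^2\}$. They have $\mu$-measure at most
$\pi/k$. On the remaining set $\LL$ we have $\Lambda\le k^9H$.
Consider the probability measures
\[
d\omega_z=G_t(y-\ell_tz)\,\frac{dy\,dt}{\pi(1+t^2)} .
\]
Apply \eqref{sub}, with $s=1$ and $t=0$, to the function \eqref{line}
attached to a point $z'$. Average the result against
$\pi^{-1}e^{-|z'-z|^2}dz'$. Since $\log H+|z|^2/2$ is subharmonic, we
get
\begin{equation}\label{logH}
\log H(z)\le C+\int\log|v|^2\,d\omega_z .
\end{equation}
The substitution $t=\tan\vartheta$ shows that $G_t(\ell_tw)$ and
$(G_t*G_t)(\ell_tw)$ both have integral $O(\la w\ra^{-1})$ against
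$dt/(1+t^2)$. Using $G_t\le\sqrt2\,G_t*G_t$, \eqref{push} and
\eqref{cord}, we deduce
\begin{equation}\label{upv}
\int|v|^2d\omega_z\le Ck\Lambda(z)\le Ck^{10}H(z),\qquad z\in\LL .
\end{equation}
In the same way, $\NN(t,y)=\int_{\LL}G_t(y-\ell_tz')\,dz'$ satisfies
\[
\int\Big(\int\NN\,d\omega_z\Big)d\mu(z)\le
C\int_{\LL}k\Lambda(z')\,dz'\le Ck^{10}.
\]
Put $\alpha'=\alpha1_{\{\NN\le k^{11}\}}$ and $\theta=c_2/(4\pi)$. On
$\LL$ we have $\int\alpha\,d\omega_z\ge\bar\alpha(z)/(2\pi)\ge2\theta$.
By Markov's inequality, $\int\alpha'd\omega_z\ge\theta$ on a subset
$\LL'\subset\LL$ with $\mu(\LL')\ge c_2/4$. For $z\in\LL'$,
inequalities \eqref{jen}, \eqref{logH} and \eqref{upv} give
$\int\alpha'|v|^2d\omega_z\ge k^{-C}H(z)$. Integrating over $\LL'$
with respect to $dz$, we find $k^{11}\delta\ge ck^{-C}$, which is more
than required.

\medskip
\noindent{\em Case (II): the hypothesis of Case (I) fails.}

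There is then $V=2^j>k^2$ such that
\[
\LL=\{z\in\mathcal D:j(z)=j\}\quad\text{satisfies}\quad
m:=\mu(\LL)\ge c/k .
\]
Put $W=V/k$, so that $W>k$. For $\sigma\in W\Z$ define
\begin{gather*}
\gamma_\sigma(\xi)=e^{-(\xi-\sigma)^2/(2W^2)},\qquad
\LL_\sigma=\{(q,p)\in\LL:\sigma\le p<\sigma+W\},\\
f_\sigma=\gamma_\sigma(D)f,\qquad
f^*_\sigma=\frac1{2\pi}\int_{\LL_\sigma}\la f,\phi_z\ra\phi_z\,dz,
\end{gather*}
and let $v_\sigma(t)=U(t)f_\sigma$, $v^*_\sigma(t)=U(t)f^*_\sigma$. We
shall estimate from both sides
\[
\Sigma=\sum_\sigma\la Af_\sigma,f_\sigma^*\ra
=\sum_\sigma\iint\alpha\,v_\sigma\overline{v^*_\sigma}\,dy\,dt .
\]
Terms of size $O(N^Ce^{-ck^2})$ will be called negligible.

Consider the functions $\gamma_\sigma(D)\phi_z$ for arbitrary $z$,
and the functions
\[
W(\gamma_\sigma(D)-\gamma_\sigma(p))\phi_z,\qquad
\gamma_\sigma(D)^{-1/2}\phi_z\qquad\text{for }z=(q,p)\in\LL_\sigma .
\]
Each is the phase space translate by $z$ of an element of a fixed
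bounded subset of $\mathcal S(\R)$. Its scalar product with
$\phi_{z'}$ is therefore $O(\la z-z'\ra^{-20})$. With
$H^*=H*\la\cdot\ra^{-20}$, the Cauchy--Schwarz and Schur inequalities
give
\begin{gather}
|\la f_\sigma,\phi_z\ra|^2\le CH^*(z)\qquad(z\in\R^2),\label{k1}\\
|\la f_\sigma,\phi_z\ra-\gamma_\sigma(p)\la f,\phi_z\ra|^2\le
CW^{-2}H^*(z)\qquad(z\in\LL_\sigma),\label{k2}\\
\sum_\sigma\|f_\sigma^*\|^2\le
\sum_\sigma\|\gamma_\sigma(D)^{-1/2}f_\sigma^*\|^2\le Cm .\label{k3}
\end{gather}

\smallskip
\noindent{\em Lower estimate for $\Sigma$.} We have
$\Sigma=\Sigma_1+\Sigma_2$, where
\begin{align*}
\Sigma_1&=\frac1{2\pi}\sum_\sigma\int_{\LL_\sigma}\bar\alpha(z)\,
\overline{\la f,\phi_z\ra}\,\la f_\sigma,\phi_z\ra\,dz,\\
\Sigma_2&=\frac1{4\pi^2}\sum_\sigma\int_{\LL_\sigma}
\overline{\la f,\phi_z\ra}\int\la f_\sigma,\phi_{z'}\ra\,
\overline{B(z,z')}\,dz'\,dz .
\end{align*}
On $\LL_\sigma$ we have $\bar\alpha\ge c_2$ and
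$\gamma_\sigma(p)\ge e^{-1/2}$. So \eqref{k2} gives
$\operatorname{Re}\Sigma_1\ge cm-C\sqrt m/k$.

In $\Sigma_2$ the region $|z'-z|>V/4$ is negligible. Indeed, where
$|p'-\sigma|\ge V/100$, the function $\la f_\sigma,\phi_{z'}\ra$ has
$L^2(dz')$ norm $O(e^{-ck^2})$, while $\|B(z,\cdot)\|\le C$. In the
rest of the region $|p'-p|\le V/50$ and $|q'-q|\ge V/5$, so that
$|B(z,z')|\le Ce^{-c|q-q'|^2}$.

For $z\in\LL$ we have $\rho_i(z)<k^{-4}\Lambda(z)$ whenever
$2^i\le V/2$. Together with \eqref{k1} and \eqref{cord}, this yields
\begin{equation}\label{light}
\int_{|z'-z|\le V/4}\frac{|\la f_\sigma,\phi_{z'}\ra|^2}{\la z-z'\ra}\,dz'
\le C\sum_{i<j}\rho_i(z)+CV^{-10}k\Lambda(z)\le Ck^{-3}\Lambda(z).
\end{equation}
Set $\beta(z)=\int_{|z'-z|\le V/4}\la z-z'\ra|B(z,z')|^2dz'$. If $z$
lies in a disc with center $z_0$ and radius $L\ge V$, the part of
$\alpha$ outside $\{|y-\ell_tz_0|\le10L\}$ contributes $O(e^{-cL^2})$
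to $B(z,z')$. By Lemma \ref{Lb}, the integral of $\beta$ over this
disc is at most $CL$.

Each $z\in\LL$ is the center of a disc of some radius $L\ge V$ whose
$\mu$-measure is $\Lambda(z)L$. Fix a dyadic number $\Lambda_0$. By
Vitali's lemma, $\LL\cap\{\Lambda_0\le\Lambda<2\Lambda_0\}$ is covered
by discs of radius at least $V$ whose radii have sum at most
$5/\Lambda_0$. Only $O(k)$ values of $\Lambda_0$ occur, so
$\int_{\LL}\Lambda\beta\,dz\le Ck$. By \eqref{light} and the
Cauchy--Schwarz inequality, $|\Sigma_2|\le C\sqrt m/k$. Since
$m\ge c/k$, we conclude that
\begin{equation}\label{lower}
|\Sigma|\ge cm .
\end{equation}

\smallskip
\noindent{\em Upper estimate for $\Sigma$.} Let $X_\sigma\subset\R$ be
the $2W$-neighborhood of the projection of $\LL_\sigma$ on the
$q$-axis, and set
\[
\Omega_\sigma=\{|t|\le1,\ y-t\sigma\in X_\sigma\},\qquad
\NN(t,y)=\sum_\sigma1_{X_\sigma}(y-t\sigma).
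\]
For $|t|\le1$, the function $v_\sigma^*$ is negligible outside
$\Omega_\sigma$. In each $\LL_\sigma$ choose a maximal family of
points with $W$-separated $q$-coordinates, and call all the chosen
points $z_i$. The discs of radius $V$ about them have overlap
$O(k^2)$, and $\Lambda(z_i)\le k^4\rho_j(z_i)$. Hence \eqref{tube} and
\eqref{cord} give, for every $y'\in\R$,
\begin{equation}\label{NN}
\iint\NN(t,y+y')|v(t,y)|^2\,\frac{dy\,dt}{1+t^2}
\le C\la y'\ra\sum_iWk\Lambda(z_i)\le C\la y'\ra k^6 .
\end{equation}
Parseval's identity on intervals of length $2\pi/W$ shows that
\[
\sum_\sigma|v_\sigma(t,y)|^2\le
C\int We^{-W^2y'^2/2}|v(t,y-y')|^2dy' .
\]
Therefore $\sum_\sigma\iint_{|t|\le1}\NN|v_\sigma|^2\le Ck^6$. By
\eqref{k3}, the set $\{\NN>k^8\}$ contributes at most $C\sqrt m/k$ to
$\Sigma$.

It remains to treat $\alpha'=\alpha1_{\{\NN\le k^8\}}$. Let
$0<\theta<1$ and $s=W^{-2}$. We apply Lemma \ref{Lh} to $\alpha'$ on
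each line $y=q+t\sigma$, and denote by $Z_\sigma$ the union of the
resulting sets $Z$. By \eqref{line}, on these lines $P_s$ corresponds
to $\gamma_\sigma(D)$ and $P_{s/2}$ to $\gamma_\sigma(D)^{1/2}$. Part
(ii) and \eqref{k3} give
\[
\sum_\sigma\iint_{Z_\sigma}\alpha'|v_\sigma|^2\le
C\theta\sum_\sigma\|\gamma_\sigma(D)^{1/2}f\|^2\le C\theta,\qquad
\sum_\sigma\iint_{Z_\sigma}\alpha'|v^*_\sigma|^2\le C\theta m .
\]
Next we use part (i), H\"older's inequality, the bound
$P_s1_{[-1,1]}\le C/(1+t^2)$, and \eqref{NN}. They give
\[
\sum_\sigma\iint_{\Omega_\sigma\setminus Z_\sigma}|v_\sigma|^2\le
C\Big(\iint\NN\alpha'|v|^2\Big)^{\theta}
\Big(\iint\frac{\NN|v|^2}{1+t^2}\Big)^{1-\theta}
\le Ck^6(k^8\delta)^\theta .
\]
Altogether,
\[
|\Sigma|\le C\sqrt m\,\big(k^{-1}+\theta+k^3(k^8\delta)^{\theta/2}\big).
\]
We compare this with \eqref{lower}, recall that $\sqrt m\ge ck^{-1/2}$,
and take $\theta=c'k^{-1/2}$ with $c'$ small. We obtain
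$(k^8\delta)^{\theta/2}\ge k^{-4}$, which proves the proposition.
\end{proof}

\subsection{An estimate for high frequencies on the surface}

\begin{proposition}\label{HF}
Under Assumptions \ref{GGCC} and \ref{Osc}, there are $C,h_0>0$ such
that
\begin{equation}\label{hf}
\|u\|\le C\big(\|\sqrt a\,u\|+h^{-1}\|(h^2\Delta_{\M}+1)u\|\big)
\end{equation}
for all $u\in H^2(\M)$ and $0<h<h_0$.
\end{proposition}

\begin{proof}
Let $a'$ satisfy \eqref{osc} and $|a-a'|\le\epsilon$. Then
$(a'-\epsilon)_+\le a$ satisfies \eqref{osc}, and it satisfies
Assumption \ref{GGCC} if $\epsilon$ is small. So we may assume that
$a$ itself satisfies \eqref{osc}, and that $a\le1$. If \eqref{hf}
fails, there are functions $u=u_h$, along a sequence $h\to0$, with
\begin{equation}\label{qm}
\|u\|=1,\qquad\|\sqrt a\,u\|=o(1),\qquad
\|(h^2\Delta_{\M}+1)u\|=o(h).
\end{equation}

\smallskip
\noindent{\em Step 1: a mollified damping sees $u$.} Let $r=Rh^{1/2}$,
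where $R$ is a large constant. Let $a_r(x)$ be the average of $a$
against a smooth bump supported in $B(x,r)$ and comparable to $r^{-2}$
on $B(x,r/2)$. Then $\partial^\beta a_r=O(r^{-|\beta|})$. By
Assumption \ref{GGCC}, the integral of $a_r$ along any geodesic of
length $T_0$ is at least $c>0$.

We use compactly supported symbols $b$ on $T^*\M$ with
$\partial^\beta b=O(r^{-|\beta|})$, quantized on the left in charts.
After rescaling, this is the usual calculus with small parameter
$h/r^2=R^{-2}$; see \cite[Section 5]{DD} and \cite[Chapter 4]{Zw}. Thus
$\operatorname{Op}_h(b)$ is bounded, and
$\operatorname{Re}\operatorname{Op}_h(b)\ge-CR^{-2}$ if $b\ge0$.
Moreover,
\[
\frac ih\Big[-\frac{h^2}2\Delta_{\M},\operatorname{Op}_h(b)\Big]
=\operatorname{Op}_h(Xb)+O(R^{-2}),
\]
where $X$ generates the geodesic flow $\Phi_t$. Let
$\psi=\psi(|\xi|)\ge0$ be supported in $[\frac12,2]$ and equal to $1$
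near $1$. With $T=2T_0$, take
\[
b=\psi\int_0^T(T-t)\,a_r\circ\Phi_t\,dt,\quad\text{so that}\quad
Xb=\psi\int_0^Ta_r\circ\Phi_t\,dt-T\psi a_r .
\]
By \eqref{qm}, the commutator has expectation $o(1)$ in the state $u$,
and $\operatorname{Op}_h(\psi)u=u+o(1)$. Hence
$T\int a_r|u|^2\ge c-CR^{-2}-o(1)$. We fix $R$ so large that
\begin{equation}\label{s1}
\int a_r|u|^2dx\ge c>0\qquad\text{for small }h .
\end{equation}

\smallskip
\noindent{\em Step 2: microlocalization.} In a chart, let
$\mathcal B=\chi\,\beta(hD)\tilde\chi$ with
$\chi,\tilde\chi,\beta\in C_c^\infty$. We claim that
\begin{equation}\label{s2}
\|\sqrt a\,\mathcal Bu\|=o(1).
\end{equation}
Up to $o(1)$ in $L^2$, the function $\tilde\chi u$ equals a function
$w$ with spectrum in $\{|\xi|\le C_0/h\}$. On lines parallel to the
$x_i$-axis, $e^{-iC_0x_i/h}w$ lies in the Hardy space $H^2$. Apply
Lemma \ref{Lh} with $s=\tau h$, where $\tau>0$ is fixed, and let first
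$h$ and then $\theta$ tend to zero. This gives
$\|\sqrt a\,e^{\tau hD_i}w\|=o(1)$. Repeating the argument, we get the
same for $e^{\tau_1hD_1+\tau_2hD_2}w$ with $\tau_1,\tau_2\ge0$. By the
Stone--Weierstrass theorem, $\beta$ is a uniform limit on
$\{|\xi|\le C_0\}$ of linear combinations of these exponentials. This
proves \eqref{s2}.

By a finite partition of unity near $S^*\M$, \eqref{s1} holds along a
subsequence with $\mathcal Bu$ in place of $u$, and with a smaller
$c$, for some $\mathcal B$ whose symbol has support as small as we
wish. For such $\mathcal B$ we have the standard representation
\begin{equation}\label{par}
\mathcal Bu=\mathcal Tf_h+o_{L^2}(1),\qquad
\mathcal Tf(x)=h^{-1/2}\int_\R e^{i\varphi(x,\eta)/h}b_0(x,\eta)f(\eta)\,d\eta .
\end{equation}
Here $\|f_h\|\le C$, the amplitude $b_0\in C_c^\infty$ has small
support, $|\nabla_x\varphi|_{\mathbf g}=1$ and
$\nabla_x\varphi_\eta\ne0$. To obtain it, one factors
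$h^2\Delta_{\M}+1$ microlocally, modulo $O(h^2)$, as an elliptic
operator times $hD_1-Q(x,hD_2;h)$, and uses Duhamel's formula and the
WKB parametrix; see \cite{KTZ} and \cite[Chapter 10]{Zw}.

As $\eta$ varies, $\nabla_x\varphi$ moves along the unit circle with
nonzero speed. Therefore
\begin{equation}\label{CS}
\det(\nabla_x\varphi_\eta,\nabla_x\varphi_{\eta\eta})\ne0 .
\end{equation}
The level curves of $\varphi_\eta(\cdot,\eta)$ are geodesics. After
subtracting a function of $\eta$ from $\varphi$, we may assume that
$|\varphi_{\eta\eta}|\le1$ near the support of $b_0$.

\smallskip
\noindent{\em Step 3: localization to a square in phase space.} Take a
real $\psi_0\in C_c^\infty(]-1,1[)$ with
$2\pi\sum_n\psi_0(\cdot-n)^2=1$. The functions
\[
e_\nu(\eta)=h^{-1/4}\psi_0(h^{-1/2}\eta-n)\,e^{-imh^{-1/2}\eta},
\qquad\nu=(n,m)\in\Z^2,
\]
form a Parseval frame. Write $f_h=\sum c_\nu e_\nu$ with
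$\sum|c_\nu|^2\le C$. Put $\eta_n=h^{1/2}n$ and
$Y_n(x)=h^{-1/2}\varphi_\eta(x,\eta_n)$. Taylor's formula in $\eta$
gives
\begin{equation}\label{wp}
\mathcal Te_\nu(x)=h^{-1/4}e^{i\varphi(x,\eta_n)/h-imn}\,
\mathcal W_n(x,Y_n(x)-m),
\end{equation}
where $\mathcal W_n(x,Y)$ is smooth and compactly supported in $x$ and
Schwartz in $Y$, uniformly in $n$ and $h$. For a bounded function $F$
let $F_{\nu\nu'}=\int F\,\mathcal Te_\nu\overline{\mathcal Te_{\nu'}}\,dx$.
We claim that, for $F\in\{a,a_r\}$, $L\ge1$, and any square
$Q\subset\Z^2$ of side $6L$,
\begin{equation}\label{HS}
\sum_{\nu,\nu'\in Q,\ |\nu-\nu'|\ge L}|F_{\nu\nu'}|^2\le
C\exp(-c(\log L)^\kappa).
\end{equation}

The entries are bounded, so we may take $L$ large. Since
$|Y_n-Y_{n'}|\le C|n-n'|$, the terms with $|n-n'|\le\epsilon L$ are
$O(L^{-\infty})$ by \eqref{wp}, if $\epsilon$ is a small constant. The
other terms are nonzero only if $L\le Ch^{-1/2}$. In these terms the
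phase has gradient of size $Lh^{-1/2}$, while each derivative of the
amplitude or of $a_r$ costs $h^{-1/2}$. Integration by parts proves
\eqref{HS} for $F=a_r$.

For $a-a_r$, note that the functions $\mathcal Te_\nu$, $\nu\in Q$,
are $O(L^{-\infty})$ in $L^2$ outside a single geodesic tube $\Gamma$
of length one and radius comparable to $Lh^{1/2}$. So it suffices to
consider $F=(a-a_r)1_\Gamma$. By \eqref{osc},
\begin{equation}\label{Fs}
\|F\|^2\le CLh^{1/2}\exp(-c(\log L)^\kappa).
\end{equation}
Let $K_F(\eta,\eta')$ be the kernel of $\mathcal T^*F\mathcal T$. For
$\tau>0$ write $\eta'=\eta+\tau\zeta$ with $1\le|\zeta|\le2$. By
\eqref{CS}, the phase
$\tau^{-1}(\varphi(x,\eta+\tau\zeta)-\varphi(x,\eta))$ has a uniformly
nondegenerate mixed Hessian in $x$ and $(\eta,\zeta)$. H\"ormander's
theorem \cite{Ho} says that the oscillatory integral operator with
such a phase and parameter $\tau/h$ has norm $O(h/\tau)$ on
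$L^2(\R^2)$. Hence
\[
\iint_{\tau\le|\eta-\eta'|\le2\tau}|K_F|^2\,d\eta\,d\eta'\le
Ch^{-2}\,\tau\,(h/\tau)^2\|F\|^2=C\tau^{-1}\|F\|^2 .
\]
We sum over dyadic $\tau\ge cLh^{1/2}$ and use the frame property and
\eqref{Fs}. This proves \eqref{HS}.

By \eqref{HS}, the matrix
$(|F_{\nu\nu'}|1_{L\le|\nu-\nu'|<2L})$ has norm
$O(\exp(-c(\log L)^\kappa))$ on $\ell^2(\Z^2)$. Fix a large integer
$N$, independent of $h$. Partition $\Z^2$ by a randomly translated
grid of squares $Q$ of side $N$, and put
$f_Q=\sum_{\nu\in Q}c_\nu e_\nu$. Two indices are separated by the
grid with probability at most $2|\nu-\nu'|/N$. Summing over dyadic
$L$, we get, for $F\in\{a,a_r\}$,
\[
\Big|\int F|\mathcal Tf_h|^2-\mathbb E\sum_Q\int F|\mathcal Tf_Q|^2\Big|
\le C\epsilon_N,\qquad\epsilon_N=\exp(-c(\log N)^\kappa).
\]
In view of Step 2, for $h$ small there is therefore a square $Q$ such
that
\[
\int a_r|\mathcal Tf_Q|^2>c\sum_{\nu\in Q}|c_\nu|^2+
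c\,\epsilon_N^{-1}\int a|\mathcal Tf_Q|^2 .
\]
The left side is at most $C\sum_Q|c_\nu|^2$. After normalizing
$\sum_Q|c_\nu|^2=1$, we have, with constants independent of $N$,
\begin{equation}\label{s3}
\int a_r|\mathcal Tf_Q|^2\ge c,\qquad
\int a|\mathcal Tf_Q|^2\le C\epsilon_N .
\end{equation}

\smallskip
\noindent{\em Step 4: rescaling.} Let $(n_0,m_0)$ be a corner of $Q$.
Define $f$ by
\[
\hat f(\xi)=h^{1/4}e^{im_0\xi}f_Q(\eta_{n_0}+h^{1/2}\xi).
\]
Then $\|f\|\le1$ and $\|yf\|+\|Df\|\le CN$. For fixed $N$, the
function $\hat f$ stays in a bounded subset of $C_c^\infty(\R)$. By
\eqref{CS},
\[
t=-\varphi_{\eta\eta}(x,\eta_{n_0}),\qquad y=Y_{n_0}(x)-m_0
\]
are coordinates, and $dx$ is comparable to $h^{1/2}dy\,dt$. We expand
the phase to second order in $\xi$. With $v(t)=U(t)f$, we find
\[
h^{1/2}|\mathcal Tf_Q(x)|^2=2\pi|b_0(x,\eta_{n_0})|^2|v(t,y)|^2+
O_N(h^{1/2}\la y\ra^{-2}).
\]
Let $\alpha(t,y)=a(x)|b_0(x,\eta_{n_0})|^2/\|b_0\|_\infty^2$. The
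second inequality in \eqref{s3} gives
$\iint\alpha|v|^2\le C\epsilon_N+o(1)$.

On a ball of radius $r$, both $t$ and $b_0$ vary by $O(h^{1/2})$, and
$y$ varies by at most $CR$. Moving the mollifier from $a$ onto
$|\mathcal Tf_Q|^2$, we see that the first inequality in \eqref{s3}
gives \eqref{hyp} for small $h$, with $c_1$ and $R_1$ independent of
$N$. We apply Proposition \ref{Model} and let $h\to0$. The result is
\[
\exp\big(-C\sqrt{\log N}\,\log\log N\big)\le C\exp(-c(\log N)^\kappa).
\]
Since $\kappa>\frac12$, this is false for large $N$.
\end{proof}

\subsection{Conclusion of Theorem \ref{T1}}\label{concl}

Consider the observability inequality
\begin{equation}\label{obs}
E_w(0)\le C\int_0^T\!\!\int_{\M}a\,|w_t|^2\,dx\,dt
\end{equation}
for finite energy solutions of $w_{tt}-\Delta_{\M}w=0$. We use two
results of \cite{BG}, valid for any nonnegative $a\in L^\infty(\M)$.
First, the high frequency estimate \eqref{hf} implies \eqref{obs} for
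some $T$; see Section 1 and the appendices there. Second, \eqref{obs}
implies Assumption \ref{GGCC}. By Proposition \ref{HF}, it remains to
compare \eqref{obs} with the stability of \eqref{P}. We follow
\cite{Ha,LT}.

Let $u$ solve \eqref{P}, let $w$ be the free wave with the same data,
and put $\mathsf D=E(0)-E(T)$. Suppose that \eqref{obs} holds. By
Duhamel's formula, $\|(u-w)_t\|\le\int_0^T\|a\,g(u_t)\|\,dt$ on
$[0,T]$. Hence
\[
E(0)\le C\int_0^T\!\!\int_{\M}a\,\big(u_t^2+g(u_t)^2\big)\,dx\,dt
\le C_*\big(\mathsf D+\Theta(\mathsf D)\big).
\]
In the last step we used \eqref{diss}, together with Assumption
\ref{Ag} where $|u_t|\ge1$ and Jensen's inequality elsewhere. So
$E(T)+\mathsf p(E(T))\le E(0)$, and the same holds on each interval
$[nT,(n+1)T]$. By \cite[Lemma 3.3]{LT}, this recursion implies
$E(nT)\le S(n)$, and $S(t)\to0$. This proves \eqref{rate} and uniform
stability.

Conversely, let \eqref{P} be uniformly stable. Choose $T$ such that
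$\mathsf D\ge\frac12$ whenever $E(0)=1$. The energy of $u-w$ at time
$T$ is nonnegative and equals $-\iint a\,g(u_t)(u_t-w_t)$. Since
$g(s)^2\le C(1+sg(s))$, we obtain
\[
\frac12\le\mathsf D\le\iint a\,g(u_t)w_t\le
C\Big(\iint a\,w_t^2\Big)^{1/2}.
\]
By homogeneity this is \eqref{obs}. Note that this last argument does
not use the smoothness of the metric. \qed

\subsection{Proof of Theorem \ref{T2}}

We construct beams which stay in a union of thin channels, although no
geodesic can stay there. Decreasing $\varpi$ if necessary, we assume
that $\varpi(s)\le s\log(1/s)$ near $0$, so that geodesics are
determined by their initial data. Fix $\chi\in C_c^\infty(]-1,1[)$
equal to $1$ on $[-\frac12,\frac12]$. Throughout, $n\ge n_0$ is a
large integer.

\smallskip
\noindent{\em Step 1: a state of the harmonic oscillator.} Put
$d=(\pi\sqrt3)^{1/2}$, $q_m=(m+\frac12)d$ and $\vartheta_j=2\pi j/3$.
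Define
\[
\Psi(q)=\sum_{m\in\Z}(-1)^{m(m-1)/2}\chi(m/n)\,\chi(n(q-q_m)),\qquad
\Psi_\vartheta=e^{-i\vartheta(D^2+q^2)/2}\Psi .
\]
Then $\|\Psi\|$ is comparable to $1$, $\|(D^2+q^2)\Psi\|\le Cn^2$, and
$\Psi_{\vartheta+2\pi}=-\Psi_\vartheta$. The operators
$S_j=\exp\big(\frac{2\pi i}d(q\cos\vartheta_j+D\sin\vartheta_j)\big)$
act by
\[
S_0\Psi(q)=e^{2\pi iq/d}\Psi(q),\qquad
S_{\pm1}\Psi(q)=\mp i\,e^{-i\pi q/d}\,\Psi(q\pm d).
\]
Evaluating near each $q_m$, we find $\|(S_j+1)\Psi\|\le C/n$ for
$j=0,\pm1$. Equivalently,
$\|(e^{2\pi iq/d}+1)\Psi_{\vartheta_j}\|\le C/n$ for all $j\in\Z$.

Let $I_n$ be the union of the closed intervals of radius $n^{-1/2}$
about those $q_m$ with $|q_m|\le n^{3/2}$. Define $I_n^*$ in the same
way with radius $3n^{-1/2}$. We have $\|q\Psi_\vartheta\|\le Cn$ and
$\|\partial_\vartheta\Psi_\vartheta\|\le Cn^2$. So Chebyshev's
inequality gives
\begin{equation}\label{inv}
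\int_{\R\setminus I_n}|\Psi_\vartheta|^2\,dq\le\frac Cn\qquad
\text{if }|\vartheta-\vartheta_j|\le2n^{-4}\text{ for some }j .
\end{equation}

No classical orbit $Q(\vartheta)=q\cos\vartheta+p\sin\vartheta$ behaves
in this way:
\begin{equation}\label{parity}
\begin{gathered}
\text{$Q$ cannot meet $I_n^*$ on each of three consecutive}\\
\text{intervals }\{|\vartheta-\vartheta_j|\le2n^{-4}\}.
\end{gathered}
\end{equation}
Otherwise $|(q,p)|\le Cn^{3/2}$, and each of the three values
$Q(\vartheta_j)$ lies within $Cn^{-1/2}$ of an odd multiple of $d/2$.
This is impossible, because their sum is zero.

\smallskip
\noindent{\em Step 2: the metric and the damping.} Choose a smooth
function $\vartheta(x)$, depending on $n$, with $\vartheta'>0$ and
\[
\vartheta\big(x+\tfrac{2\pi}3\big)=\vartheta(x)+\tfrac{2\pi}3,\qquad
\vartheta(x)=n^{-4}x\ \text{ on }\
J_0=\big\{|x|\le\tfrac\pi3-\tfrac1n\big\}.
\]
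Put $J_j=J_0+\vartheta_j$, $w=(\vartheta')^{-1/2}$ and
$K_n=w^{-4}-w''/w$. Note that $w=n^2$ on each $J_j$. We use two
classical identities \cite{LR}, which can be checked by
differentiation. The solutions of $Y''+K_nY=0$ are the functions
$Y=w\,Q(\vartheta)$, with $Q$ a classical orbit. Moreover,
\begin{equation}\label{LRU}
\mathcal U(x,Y)=w^{-1/2}e^{iw'Y^2/(2w)}\Psi_{\vartheta(x)}(Y/w)
\quad\text{solves}\quad
2i\,\mathcal U_x+\mathcal U_{YY}=K_nY^2\mathcal U .
\end{equation}

On $\T^2=(\R/2\pi\Z)^2$ set $y_n=2^{-n}$ and
\[
\mathbf g=\Big(1+\sum_{n\ge n_0}\mathsf f_n\Big)(dx^2+dy^2),\qquad
\mathsf f_n=-K_n(x)(y-y_n)^2\chi\Big(\frac{y-y_n}{r_n}\Big).
\]
We have $|\nabla\mathsf f_n|\le C_nr_n$ and
$|\nabla^2\mathsf f_n|\le C_n$, with $C_n$ independent of $r_n$.
Choose $r_n\le16^{-n}$ so small that $C_nr_n$ and $C_nr_n/\varpi(r_n)$
are at most $16^{-n}$. By the concavity of $\varpi$, property (1)
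holds, the exceptional geodesic being $\{y=0\}$. The circle $\{y=y_n\}$
is a closed geodesic with Jacobi equation $Y''+K_nY=0$.

The metric is now fixed. For large numbers
$\lambda_n\in\mathbb N+\frac12$, chosen below, put
\[
\mathcal Y_n=y_n+\lambda_n^{-1/2}n^2I_n,\qquad
\mathcal Y_n^*=y_n+\lambda_n^{-1/2}n^2I_n^* .
\]
These sets lie in $\{|y-y_n|<r_n/2\}$. Let $\omega$ be the complement
of $\T\times(\{0\}\cup\bigcup\mathcal Y_n)$, and let $a=1_\omega$.

\smallskip
\noindent{\em Step 3: Assumption \ref{GGCC}.} We claim that, if
$\lambda_n$ is large, every geodesic of length $20$ spends time at
least $1$ outside $\T\times\mathcal Y_n^*$. If not, there are
counterexamples along a sequence $\lambda_n\to\infty$, with $n$ fixed.
A subsequence converges to a geodesic which lies on $\{y=y_n\}$ for a
set of times of positive measure, and so runs along this circle. Thus
these geodesics are graphs $y=y(x)$. After normalization in $C^1$, and
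along a subsequence, $y-y_n$ converges to a nonzero Jacobi field. Its
zeros are isolated, so $\lambda_n^{1/2}(y-y_n)$ is bounded. A further
subsequence of $\lambda_n^{1/2}(y-y_n)$ converges to a Jacobi field
$wQ(\vartheta)$. Each $J_j$ has length greater than $2$, so this field
meets $n^2I_n^*$ on three consecutive intervals $J_j$. This
contradicts \eqref{parity}.

Next we show that every geodesic of length $20$ spends time at least
$1$ outside $\T\times\bigcup\mathcal Y_n^*$. Its vertical momentum
$\eta$ is constant outside the strips $\{|y-y_n|\le r_n\}$, and
$|\dot\eta|\le16^{-n}$ in the $n$-th strip. Suppose that
$|\eta|\le4^{-n}$ at some point of the $n$-th strip. Then the geodesic
stays within $C4^{-n}$ of $\{y=y_n\}$ and meets no other strip, so the
previous claim applies. Otherwise $y$ is monotone, and the total time
spent in the strips is at most $C\sum4^nr_n\le1$.

The intervals of $\bigcup\mathcal Y_n^*$ are disjoint, and they are
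the triples of those of $\bigcup\mathcal Y_n$. So if
$y\notin\bigcup\mathcal Y_n^*$, the set $\bigcup\mathcal Y_n$ fills at
most half of any interval centered at $y$. Hence
$\int_{B(\gamma(t),r)}a\ge cr^2$ for a set of times $t$ of measure at
least $1$. Each point lies in $B(\gamma(t),r)$ for a time $O(r)$.
Assumption \ref{GGCC} follows, with $T_0=20$.

\smallskip
\noindent{\em Step 4: Assumption \ref{Osc}.} For an interval $I$ of
length $r$ and $|\tau|\le\rho\le r$, counting the intervals of $I_n$
gives
\begin{align*}
\frac1r\int_I|1_{I_n}(q+\tau)-1_{I_n}(q)|\,dq
&\le\frac Cr\min(1+r,n^{3/2})\min(\rho,n^{-1/2})\\
&\le C\Big(\frac\rho r\Big)^{1/4}
\min\Big(1,\frac{\operatorname{diam}I_n}r\Big)^{3/4}.
\end{align*}
The last bound is scale invariant, so it holds for $\mathcal Y_n$. Of
the sets $\mathcal Y_n$ within distance $r$ of $I$, all but at most
one have $\operatorname{diam}\mathcal Y_n\le2^{-n}\le Cr$. So the sum
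over $n$ is $O((\rho/r)^{1/4})$. Covering a tube by $O(1/r)$ squares
of side $r$, we obtain \eqref{osc}.

\smallskip
\noindent{\em Step 5: failure of stability.} Set
\[
u_n=\lambda_n^{1/4}e^{i\lambda_nx}\,
\mathcal U\big(x,\lambda_n^{1/2}(y-y_n)\big)\,
\chi\big(2(y-y_n)/r_n\big).
\]
This is a function on $\T^2$, since $e^{i\lambda_nx}$ and $\mathcal U$
are both antiperiodic. For $\lambda_n$ large, its norm is comparable
to $1$. By \eqref{LRU}, $\|(\Delta_{\M}+\lambda_n^2)u_n\|$ is bounded
independently of $\lambda_n$. We choose $\lambda_n$ so large that this
bound is at most $\lambda_n/n$. The intervals $J_j$ cover the circle
up to length $6/n$, so \eqref{inv} gives $\int a|u_n|^2\le C/n$.

Consider the free wave with data $(u_n/\lambda_n,iu_n)$. Its energy is
bounded below. By Duhamel's formula, on $[0,T]$ it differs from
$e^{i\lambda_nt}u_n/\lambda_n$ by $O(T/n)$ in the energy norm. Taking
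real and imaginary parts, we see that \eqref{obs} fails for every $T$.
By the last paragraph of Subsection \ref{concl}, problem \eqref{P} is
not uniformly stable. \qed

\end{document}
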